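# Late-time asymptotics for every solution to the wave equation on spherically symmetric and Kerr spacetimes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the late-time behaviour of every solution to the wave equation with smooth, compactly supported data on two classes of backgrounds: sub-extremal Kerr spacetimes, and spherically symmetric, stationary, asymptotically flat spacetimes of non-zero mass without stable trapping. Either the solution vanishes after a finite advanced time, or it has a non-zero polynomial tail. We compute this tail from the data, uniformly from the event horizon to null infinity. No genericity is assumed, and the condition on trapping is necessary. On Kerr and Reissner–Nordström we obtain the expansion to all orders. On Kerr this proves the polyhomogeneity conjectured by Hintz.

## 1. Introduction

### 1.1 Introduction and background

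We study solutions to
$$\Box_g\psi=0\tag{1.1}$$
with smooth, compactly supported data. Price [P] predicted that on Schwarzschild the $\ell$-th spherical harmonic mode decays like $t^{-2\ell-3}$ at fixed radius. Upper bounds were proved in [DSS, T], among other works.

The first proof of asymptotics is due to Angelopoulos, Aretakis and Gajic [AAG1]. They considered spherically symmetric, stationary spacetimes on which energy boundedness and integrated local energy decay hold. They showed that
$$\psi=-8I_0^{(1)}[\psi]\,\tau^{-3}+O(\tau^{-3-\epsilon})\tag{1.2}$$
at bounded radius, together with a global version of this formula. Here $I_0^{(1)}[\psi]$ is their time-inverted Newman–Penrose constant.

Hintz [H] extended (1.2) to Kerr and to more general stationary metrics, with error $O(\tau^{-4+\epsilon})$. Higher modes were treated in [H, AAG3, AAG4, MZ], dynamical backgrounds in [LO], and non-compact data in [Ar]. These works leave three questions.

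1. **(Non-generic data)** They identify the tail when certain functionals of the data are non-zero. For spherically symmetric solutions, [AAG1] characterizes superpolynomial decay by the vanishing of infinitely many constants, but does not decide whether this can happen. Does every solution have a tail?

2. **(Higher-order terms)** The first logarithmic correction to the radiation field was obtained in [AAG2]. Further terms have been computed formally [CO, CKNO]. Hintz [H, §1.1] conjectured a full polyhomogeneous expansion on Kerr.

3. **(The decay hypothesis)** For which metrics in the class of [AAG1] does (1.2) actually hold?

We answer these questions.

### 1.2 The main theorems

#### 1.2.1 Notation

We consider two families of metrics.

**(S)** $g=-D\,dt^2+D^{-1}dr^2+r^2d\Omega^2$, where $D$ is smooth and
$$D=1-2M/r+O_\infty(r^{-1-\beta}),\qquad M\ne0,\quad 0<\beta<1.$$
The symbol $O_j$ means that the bound persists under up to $j$ applications of $r\partial_r$. There are two cases.

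- In *Case I*, $r\ge r_+>0$, $D(r_+)=0<D'(r_+)$, and $D>0$ for $r>r_+$. The future event horizon is included.
- In *Case II*, $r\geq 0$, and $D$ is a positive smooth function of $r^2$ with $D(0)=1$.

We put $\Delta=r^2D$ and $a=0$.

**(K)** The Kerr metric with $|a|<M$, in Boyer–Lindquist coordinates $(t,r,\theta,\varphi)$, with $\Delta=r^2-2Mr+a^2$. The future event horizon is included.

A metric in (S) *has a well* if $D/r^2$ is smaller at some $r_2$ than at some $r_1<r_2$ and at some $r_3>r_2$. This is stable trapping. Sub-extremal Reissner–Nordström has no well.

Let $dx/dr=(r^2+a^2)/\Delta$, with $x(0)=0$ in Case II. Put $u=t-x$, $v=t+x$, $\rho=r-M$ and $T=\partial_t$. Fix a smooth time function $\tau=t-h(r)$ which equals $v$ near the horizon, $t$ near the centre, and $u$ for large $r$.

The data are posed on a spacelike hypersurface $\Sigma$ on which $t$ is a function of $r$, and which ends at spacelike or null infinity. In the black hole case, either $\Sigma$ crosses the future horizon, or $\Sigma=\{t=0\}$ and the data are supported in $r>r_+$.

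For each spherical harmonic $Y_{\ell m}$ there is a unique smooth stationary solution $W_{\ell m}=w_{\ell m}(r)Y_{\ell m}$ with $w_{\ell m}/r^\ell\to1$. In (2.4) we associate with the data a function $J_{\ell m}(s)$, holomorphic near $s=0$. Let $k=k_{\ell m}\in\mathbb N_0\cup\{\infty\}$ be its order of vanishing at $0$, and let $I_{\ell m}$ be its first non-zero Taylor coefficient. Set
$$n=\min_{\ell,m}(2\ell+k_{\ell m}+3),\qquad n'=\min_{\ell,m}(\ell+k_{\ell m}+2),\qquad c_\ell=\frac{(-1)^\ell4^{\ell+1}\ell!^2}{(2\ell+1)!}.$$
For $k<\infty$ define
$$\Psi_{\ell m}=c_\ell M I_{\ell m}W_{\ell m}\,T^{k+1}\!\left[\frac1{\big(\tau(\tau+2r)\big)^{\ell+1}}\right],\qquad \mathcal E_{\ell m}=\frac{\langle r\rangle^\ell}{\tau^{\ell+k+2}(\tau+r)^{\ell+1}}.$$

#### 1.2.2 The tail of an arbitrary solution

**Theorem 1.1.** *Let $g$ belong to* (K), *or to* (S) *without a well. Let $\psi$ solve (1.1) with smooth, compactly supported data.*

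*(a) If $n=\infty$, then $\psi=0$ in $\{v\ge v_0\}$ for some $v_0$. In Case II, $\psi\equiv0$.*

*(b) If $n<\infty$, let $\Psi$ and $\mathcal E$ be the sums of $\Psi_{\ell m}$ and $\mathcal E_{\ell m}$ over the finitely many $(\ell,m)$ with $\ell+k_{\ell m}+2<n$. There are $C,\epsilon>0$ such that, for large $\tau$ and all $r$,*
$$|\psi-\Psi|\le C\tau^{-\epsilon}\mathcal E.\tag{1.3}$$

*The same holds in the presence of a well if $\psi$ has finitely many spherical harmonic modes.*

The norm $\|\Psi\|_{L^2(\mathbb S^2)}$ is comparable to $\mathcal E$ for all $r\ge r_+$, or for all $r\ge1$ in Case II. Thus (1.3) gives the leading term everywhere.

If $k_{00}=0$, then $MI_{00}Y_{00}=I_0^{(1)}[\psi]$, and (1.3) is the main asymptotic formula of [AAG1]. In general it gives the following.

**Corollary 1.2.** *In case (b), $\tau^n\psi$ converges uniformly at bounded radius, horizon included, to the non-zero stationary solution*
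$$M\sum_{2\ell+k+3=n}(-1)^{k+1}\frac{(n-1)!}{(2\ell+1)!}\,c_\ell I_{\ell m}W_{\ell m}.$$
*Along null infinity, $u^{n'}r\psi$ converges to the non-zero function*
$$M\sum_{\ell+k+2=n'}(-1)^{k+1}\frac{(n'-1)!}{2^{\ell+1}\ell!}\,c_\ell I_{\ell m}Y_{\ell m}.$$
*Consequently, a solution which decays faster than every power along the horizon, along null infinity, or on one sphere $r=r_0>0$, vanishes for large $v$.*

#### 1.2.3 Asymptotics to all orders

**Theorem 1.3.** *In case (b), suppose also that $\Delta/r^2$ is holomorphic in $1/r$ near $r=\infty$, as it is for Kerr and Reissner–Nordström. For every $N$ and every $\vartheta\in(0,1)$ there are finite sums such that*
$$\psi=\sum_{j\ge0}\ \sum_{0\le 2i\le j}\psi_{ji}\,\frac{\log^i\tau}{\tau^{n+j}}+O(\tau^{-N})\qquad\text{for }r\le\tau^{1-\vartheta},\tag{1.4}$$
$$r\psi=\sum_{j\ge0}\ \sum_{0\le i\le j}\Phi_{ji}\Big(\frac\rho\tau,\theta,\varphi\Big)\frac{\log^i\tau}{\tau^{n'+j}}+O(\tau^{-N})\qquad\text{for }\tau^\vartheta\le r\le\infty.\tag{1.5}$$
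*The $\psi_{ji}$ are smooth and independent of $\tau$. On Kerr, $\psi$ is polyhomogeneous on the blow-up of $[\tau_0,\infty]_\tau\times[r_+,\infty]_r\times\mathbb S^2$ at the corner $\tau=r=\infty$.*

On these backgrounds the error in (1.2) is therefore $O(\tau^{-4})$, and no logarithm appears before order $\tau^{-5}$. The exponent $4$ is optimal, as one sees by translating $\psi$ in time.

#### 1.2.4 Sharpness of the hypotheses

**Theorem 1.4.** *Let $g$ belong to* (S).

*(i) If $g$ has a well, there are a compact set $K$ and a solution with smooth, compactly supported data such that $\limsup_{t\to\infty}t^\delta\|\psi(t)\|_{L^2(K)}=\infty$ for every $\delta>0$.*

*(ii) In Case I, if $\Sigma$ crosses the future horizon, there are non-zero solutions which vanish for large $v$.*

*(iii) In Case I, if $D$ is real analytic on $[r_+,\infty)$ and $\Sigma=\{t=0\}$, then $n=\infty$ only for $\psi\equiv0$.*

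In particular, on Schwarzschild and sub-extremal Reissner–Nordström, every non-zero solution with data in $C_c^\infty(\{t=0\})$ has an exact polynomial tail. The hypothesis $M\neq0$ cannot be dropped, by Huygens' principle on Minkowski space.

Unlike [AAG1], we do not treat data of finite regularity or non-compact support. We do not settle the corresponding questions for stationary metrics without separability.

### 1.3 Overview of techniques

**Step 1: A generating function for the charges.** At bounded radius, the singular part of the Laplace transform of a mode is a product. One factor depends only on the metric, and the other is $J_{\ell m}(s)$. This factorization goes back to Leaver [Le]. We show that the first factor is non-zero by comparison with the Coulomb equation (Section 3).

**Step 2: Rigidity.** The Taylor coefficients of $J_{\ell m}$ play the role of the time-inverted constants of [AAG1]. Since $J_{\ell m}$ is holomorphic, they cannot all vanish unless $J_{\ell m}\equiv0$. If this happens for every mode, no radiation leaves a bounded region, and unique continuation applies (Section 6).

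**Step 3: Summation.** We prove a resolvent estimate allowing arbitrarily degenerate photon spheres; compare Christianson [Ch]. We commute it with the scaling vector field, as in [T], and remove the high modes by the zero-energy iteration of [H] (Section 4). On Kerr we quote the basic decay estimate from [H]. The leading term follows in Section 5.

**Step 4: All orders.** The logarithms are generated by the monodromy of the radial equation around $r=\infty$ (Section 7). Its exponent is the shift in the renormalized angular momentum of [MST]. Complete low-energy expansions in other settings were obtained in [GHS, Su].

Section 8 proves Theorem 1.4(i) by a standard quasimode argument; compare Keir [K].

## 2. The geometric setting

### 2.1 The forward problem

Multiply $\psi$ by a cutoff which vanishes to the past of $\Sigma$ and equals $1$ slightly to its future. We keep the name $\psi$ for the product. It is the forward solution of
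$$-\Box_g\psi=F,$$
where $F$ is smooth and compactly supported, say in $\{r<r_F,\ v<v_0\}$. The support may meet the horizon. On Kerr, smoothness there refers to the coordinates $(\tau,r,\theta,\varphi_*)$, where $d\varphi_*=d\varphi+a\,dr/\Delta$ near the horizon and $\varphi_*=\varphi$ for large $r$.

Let $\mathcal A^j$ be the space of smooth functions of $(r,\theta,\varphi_*)$ which are $O(r^{-j})$ together with all derivatives along $r\partial_r$ and rotations. We use the following consequence of [H, Theorems 1.2 and 4.5].

> On sub-extremal Kerr, the forward solution with source $F\in C_c^\infty(\mathbb R_\tau;\mathcal A^5)$ satisfies
> $$|\psi|\le C\langle\tau\rangle^{-2}(\langle\tau\rangle+r)^{-1},\tag{2.1}$$
> and so do all its derivatives along $\langle\tau\rangle T$, $r\partial_r$ and rotations.

### 2.2 Separation of variables

Write $\hat\psi(s)=\int e^{-st}\psi\,dt$. The transform with respect to $\tau$ is $\widetilde\psi=e^{sh}\hat\psi$. On the imaginary axis we write $s=-i\sigma$.

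Let $S=S_{\ell m}(s)$ and $\Lambda=\Lambda_{\ell m}(s)$ be the eigenfunction and eigenvalue of $-\Delta_{\mathbb S^2}-a^2s^2\sin^2\theta$, with azimuthal number $m$, which reduce to $Y_{\ell m}$ and $\lambda=\ell(\ell+1)$ at $s=0$. They are holomorphic in a disc independent of $(\ell,m)$. Let $S^*$ be $S$ with $\varphi$ replaced by $-\varphi$, and normalize $\int SS^*d\Omega=1$. For real $s^2$ the $S_{\ell m}$ form an orthonormal basis.

With $\varrho^2=r^2+a^2\cos^2\theta$, the coefficient $y=\int\hat\psi S^*d\Omega$ solves
$$-(\Delta y')'+\left[\frac{((r^2+a^2)s+iam)^2}{\Delta}-2iams+\Lambda\right]y=G:=\int\varrho^2\hat FS^*d\Omega.\tag{2.2}$$

Call $y$ *regular* if $e^{sh}yS$ is smooth at the horizon or centre. Put $\kappa=\Delta'(r_+)/(2(r_+^2+a^2))$. For $e^{sh}yS$ the horizon is a regular singular point, with exponents $0$ and a number of real part $-\operatorname{Re}s/\kappa$. At the centre the exponents are $\ell$ and $-\ell-1$.

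Volterra iteration therefore gives a regular solution $y_0$ of (2.2), and a regular homogeneous solution $p(s,r)$ whose leading coefficient is independent of $s$. Both are holomorphic in a disc about $s=0$ which is independent of $(\ell,m)$.

The function $w=p(0,\cdot)$ has no zeros, except possibly at the centre, and it grows like $r^\ell$. If $am=0$, this follows from $(\Delta w')'=\lambda w$ by monotonicity. If $am\ne0$, it follows because $\operatorname{Im}(\Delta\bar ww')$ is a non-zero constant. We normalize $w/r^\ell\to1$.

For $\operatorname{Re}s\ge0$, $s\ne0$, call $y$ *outgoing* if $re^{sx}y$ has a finite limit at infinity. The solution $p$ is never outgoing. In (S), this follows from positivity of the energy when $\operatorname{Re}s>0$, and from constancy of $\operatorname{Im}(\Delta\bar pp')$ when $s$ is imaginary. In (K) it is mode stability [W, SR]. Let $Q$ be the outgoing homogeneous solution with
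$$\Delta(Qp'-Q'p)=1.\tag{2.3}$$

The modes of $\hat\psi$ are regular and outgoing. In (K) this follows from (2.1). In (S) it follows for $\operatorname{Re}s>0$ from the energy estimate, which also shows that each mode is tempered in time. The solution of (2.2) extends continuously to $\operatorname{Re}s\ge0$ (at $s=0$ by Proposition 3.1), so its boundary value is the Fourier transform of the mode.

### 2.3 The charges

Let $Z=e^{-st}pS^*$, which solves $\Box_gZ=0$. Define
$$J_{\ell m}(s)=\int pG\,dr=\int FZ\,d\mathrm{vol}_g.\tag{2.4}$$
At the horizon, $|pG|\lesssim(r-r_+)^{\operatorname{Re}s/\kappa}$. Hence $J_{\ell m}$ is holomorphic in a disc independent of $(\ell,m)$.

For $s>0$ it equals the flux $\int_\Sigma(Z\,n_\Sigma\psi-\psi\,n_\Sigma Z)$ of the original solution, where $n_\Sigma$ is the future unit normal. So it depends only on the data. Green's identity and (2.3) give
$$y=J_{\ell m}\,Q\qquad\text{for }r\ge r_F.\tag{2.5}$$

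## 3. The low-frequency expansion of a single mode

Fix $(\ell,m)$. Put $\gamma=2Ms$ and $\omega=|s|+\rho^{-1}$, and work in $\rho\ge R$ with $R$ large. Since $\Delta=\rho^2(1+O_\infty(\rho^{-1-\beta}))$, the substitution $\eta=\sqrt\Delta\,y$ turns the homogeneous equation (2.2) into
$$\eta''=\Big(s^2+\frac{4Ms^2}\rho+\frac\lambda{\rho^2}+E(s,\rho)\Big)\eta,\qquad |E|\lesssim\rho^{-1-\beta}\omega^2,\tag{3.1}$$
with $E$ holomorphic in $s$.

For $E=0$ this is Whittaker's equation. We normalize its outgoing solution as
$$\eta_C=\frac{\Gamma(\ell+1+\gamma)}{(2\ell)!}(2s)^\ell W_{-\gamma,\ell+\frac12}(2s\rho)=\frac{s^{2\ell+1}e^{-s\rho}}{(2\ell)!\,\rho^{\ell}}\int_0^\infty e^{-s\tau}\tau^{\ell+\gamma}(\tau+2\rho)^{\ell-\gamma}d\tau.\tag{3.2}$$

**Proposition 3.1.** *There are $s_0>0$, $b\in\mathbb C$ and a homogeneous solution $q$, holomorphic in $|s|<s_0$, with the following properties.*

*(i) For $R\le\rho\le1/|s|$, we have $p=O_1(\rho^\ell)$ and $q=O_1(\rho^{-\ell-1})$.*

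*(ii) For $\operatorname{Re}s\ge0$ and $0<|s|<s_0$, we have $Q=q+\mu(s)p$, where*
$$\mu(s)=\frac{c_\ell M}{(2\ell+1)!}s^{2\ell+2}\log s+O(|s|^{2\ell+2+\beta}).\tag{3.3}$$

*(iii) For imaginary $s$ with $0<|s|<s_0$, and all $\rho\ge R$,*
$$(2\ell+1)\sqrt\Delta\,Q=(1+bs)\,\eta_C+O(\omega^{\ell+1+\beta}).\tag{3.4}$$

*Proof.* **The Coulomb equation.** The series for the confluent hypergeometric function $U$ at integer parameter [DLMF, 13.2.9] gives $\eta_C=q_C+\mu_C\log s\;p_C$. Here
$$\mu_C=\frac{(2s)^{2\ell+1}}{(2\ell)!(2\ell+1)!}\prod_{|j|\le\ell}(\gamma+j)=\frac{c_\ell M}{(2\ell)!}s^{2\ell+2}\big(1+O(s^2)\big).$$
The solutions $p_C$ and $q_C$ are holomorphic in $s$, and equal $\rho^{\ell+1}$ and $\rho^{-\ell}$ at $s=0$. For $|s|\rho\le2$ they are $O_1(\rho^{\ell+1})$ and $O_1(\rho^{-\ell})$ respectively.

**A holomorphic basis.** We construct solutions of (3.1), holomorphic in $s$, such that
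$$\tilde p=p_C+O_1(\rho^{\ell-\beta}),\qquad\tilde q=q_C+O_1(\rho^{-\ell-1-\beta})\qquad\text{for }|s|\rho\le1.\tag{3.5}$$
Let $B=s^2+4Ms^2/\rho+E$. The correction $z$ must solve $z''-\lambda\rho^{-2}z-Bz=f$, with $f=Ep_C$ or $f=Eq_C$. For $|s|\rho\le2$ we have $B=O(\rho^{-2})$ and $f=O(\rho^{\alpha-2})$, where $\alpha=\ell-\beta$ or $\alpha=-\ell-1-\beta$. By Cauchy's estimates, their $j$-th Taylor coefficients in $s$ are $O(\rho^{j-2})$ and $O(\rho^{\alpha+j-2})$.

At $s=0$ the homogeneous equation has solutions asymptotic to $\rho^{\ell+1}$ and $\rho^{-\ell}$. Since $\alpha\notin\mathbb Z$, variation of constants determines successive Taylor coefficients $z_j=O_1(\rho^{\alpha+j})$, each integral being taken from $R$ or from $\infty$.

Stop after $N=2\ell+4$ terms. The remainder has source $O(|s|^N\rho^{\alpha+N-2})$, and we give it zero Cauchy data at $R$. We have $\alpha+N>\ell+1$ and $\int_R^{1/|s|}\rho|B|\,d\rho\lesssim1$. Volterra iteration therefore bounds the remainder by $O_1(|s|^N\rho^{\alpha+N})$, which proves (3.5).

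**Matching.** On $|s|\rho\ge1$ we have $|s|^{-1}\int_\rho^\infty|E|\lesssim|s|\rho^{-\beta}$. Volterra iteration from infinity gives an outgoing solution $\eta_+$ of (3.1) with
$$|\eta_+-\eta_C|+|s|^{-1}|\eta_+'-\eta_C'|\lesssim|s|^{\ell+1}\rho^{-\beta}\,|e^{-s\rho}(s\rho)^{-\gamma}|.\tag{3.6}$$
Take Wronskians with $\tilde p$ and $\tilde q$ at $\rho=1/|s|$. By (3.5) and (3.6),
$$\eta_+=A(\tilde q+\tilde\mu\tilde p),\qquad A=1+O(|s|^{1+\beta}),\qquad\tilde\mu=\mu_C\log s+O(|s|^{2\ell+2+\beta}).\tag{3.7}$$
For imaginary $s$ it follows that $\eta_+=\eta_C+O(\omega^{\ell+1+\beta})$ on all of $\rho\geq R$. Also $\eta_C=O(\omega^\ell)$.

Write $\sqrt\Delta\,p=\alpha_1\tilde p+\alpha_2\tilde q$ and $\mathcal W=\tilde q\tilde p'-\tilde q'\tilde p$. These coefficients are holomorphic, with $\alpha_1(0)=1$ and $\mathcal W(0)=2\ell+1$. By (2.3),
$$\sqrt\Delta\,Q=\frac{\tilde q+\tilde\mu\tilde p}{(\alpha_1-\tilde\mu\alpha_2)\mathcal W}.$$
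This gives (iii). It also gives (i) and (ii), with
$$\sqrt\Delta\,q=\frac{\tilde q}{\alpha_1\mathcal W},\qquad \mu=\frac{\tilde\mu}{\alpha_1(\alpha_1-\tilde\mu\alpha_2)\mathcal W}.\qquad\square$$

By (2.5), the function $y_1=y-\mu Jp$ is a regular solution of (2.2) which equals $Jq$ for $r\ge r_F$. It differs from $y_0$ by a multiple of $p$, and evaluation at one radius shows that this multiple is holomorphic. Thus
$$y=y_1+\mu Jp,\qquad y_1\text{ regular and holomorphic near }s=0.\tag{3.8}$$

## 4. Global estimates

### 4.1 A resolvent estimate in spherical symmetry

In §4.1 and §4.2, primes denote $x$-derivatives. For $g$ in (S), the function $\phi=ry$ solves
$$L\phi:=-\phi''+(V-\sigma^2)\phi=f,\qquad V=\lambda V_0+V_1,\quad V_0=\frac D{r^2},\quad V_1=\frac Dr\frac{dD}{dr},$$
with $f=DG/r$. The boundary conditions are that $\phi$ is bounded, $\phi'\mp i\sigma\phi\to0$ as $x\to\pm\infty$, and $\phi=O(x)$ at the centre.

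Put $d=\langle x\rangle$ in Case I and $d=x$ in Case II, and let
$$\|\phi\|=\sup\big(|\phi'|+|\sigma\phi|+|\phi|/d\big).$$

**Lemma 4.1.** *For real $\sigma\ne0$, we have $\|\phi\|\le C_\ell\|f\|_{L^1}$. If there is no well, then $C_\ell\le C(1+\ell)^3$.*

*Proof.* **Fixed $\ell$.** Let $d_\sigma=\min(d,1/|\sigma|)$. Put $\mathsf m=d_\sigma^{\ell+1}$, except that $\mathsf m=1$ for $x\le1$ in Case I. Both $\mathsf m$ and $\mathsf m/d_\sigma$ are non-decreasing up to constant factors. We claim that the regular and outgoing homogeneous solutions $\phi_-,\phi_+$ can be normalized to have Wronskian $1$ and
$$|\phi_-|+d_\sigma|\phi_-'|\lesssim\mathsf m,\qquad|\phi_+|+d_\sigma|\phi_+'|\lesssim d_\sigma/\mathsf m.\tag{4.1}$$
Green's formula then gives the estimate.

On $\{|\sigma|d\ge1\}$ we have $\int|V|\lesssim|\sigma|$. By Grönwall's inequality, $|\phi_\pm'|^2+\sigma^2|\phi_\pm|^2$ varies by a bounded factor on each component of this set.

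For small $\sigma$, take $\phi_-=rp$ and $\phi_+=rQ$. Proposition 3.1 gives (4.1) for $1\le x\le1/|\sigma|$. For $x\le1$ it follows by Volterra iteration, since $V$ decays exponentially at the horizon and $V-\lambda/x^2$ is bounded at the centre.

For $|\sigma|\gtrsim1$, only the Wronskian needs comment. In Case I the Jost solutions have Wronskian at least $2|\sigma|$ in modulus, by flux conservation. In Case II take the real solution $\phi_-\sim x^{\ell+1}$. Its Wronskian with the Jost solution has modulus $\lim_{x\to\infty}(\phi_-'^2+\sigma^2\phi_-^2)^{1/2}$, which is comparable to $|\sigma|^{-\ell}$. This proves (4.1).

**Large $\ell$.** By density, let $f\in C_c^\infty$. Put $\mathcal B=\|f\|_{L^1}\|\phi\|$. Integrating $(\operatorname{Im}\phi'\bar\phi)'=-\operatorname{Im}f\bar\phi$ gives $\sigma^2|\phi(\pm\infty)|^2\le\mathcal B$. The function $\mathsf e=|\phi'|^2+(\sigma^2-V)|\phi|^2$ satisfies
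$$\mathsf e'=-V'|\phi|^2-2\operatorname{Re}f\bar\phi'.\tag{4.2}$$
For any real function $X$ we therefore have
$$\Big(X\mathsf e+X'\operatorname{Re}\phi'\bar\phi-\tfrac12X''|\phi|^2\Big)'=2X'|\phi'|^2-\big(XV'+\tfrac12X'''\big)|\phi|^2-\operatorname{Re}f(2X\bar\phi'+X'\bar\phi).$$

Let $x_0$ be a maximum point of $V_0$ in Case I, and let $x_0=0$ in Case II. Choose $A$ so large that $V_0'\neq0$ for $|x-x_0|\ge A$. Let $\xi$ be smooth, compactly supported, and equal to $e^{K(x-x_0)^2}$ for $|x-x_0|\le A$. Take $X=\int_{x_0}^x\xi^2$ in Case I and $X=1+\int_0^x\xi^2$ in Case II.

Since there is no well, $XV_0'\le0$. The boundary terms at the centre vanish for $\ell\ge2$. Integration gives
$$\int2|(\xi\phi)'|^2+\big(\xi\xi''-\xi'^2-XV_1'-\lambda XV_0'\big)|\phi|^2\,dx\lesssim\mathcal B.$$
For $|x-x_0|\le A$ we have $\xi\xi''-\xi'^2=2K\xi^2$ and $|X|\le(1+A)\xi^2$. So a large $K$ makes the coefficient of $|\phi|^2$ positive there. For $|x-x_0|\ge A$ we have $|V_1'|\lesssim|V_0'|$, so the last term dominates once $\lambda$ is large.

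Put $(\mathsf b,l)=(x^{-3},x)$, except that $(\mathsf b,l)=(e^{2\kappa x},1)$ for $x\le1$ in Case I. We have shown $\int\mathsf b|\phi|^2\lesssim\mathcal B$. Since $|V'|\lesssim\lambda\mathsf b$, (4.2) gives $|\mathsf e|\lesssim\lambda\mathcal B$. Averaging over $[x,x+\varepsilon l]$ gives
$$\mathsf b\,l\,|\phi|^2\lesssim\varepsilon^2\|\phi\|^2+\varepsilon^{-1}\mathcal B.$$
Since $|V|\lesssim\lambda\mathsf bl$, these bounds control $|\phi'|^2+\sigma^2|\phi|^2=\mathsf e+V|\phi|^2$. They also control $|\phi|/d$, after integrating $\phi'$ on the horizon side. Thus $\|\phi\|^2\lesssim\lambda\varepsilon^2\|\phi\|^2+\lambda\varepsilon^{-1}\mathcal B$. Take $\varepsilon$ to be a small multiple of $\lambda^{-1/2}$. $\square$

### 4.2 Regularity in the frequency

**Proposition 4.2.** *Under the hypotheses of Theorem 1.1, for all $j$ and real $\sigma\ne0$,*
$$|(\sigma\partial_\sigma)^j\widetilde\psi|\le C_j|\sigma|^{-1}\langle r\rangle^{-1}.$$

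*Proof.* In (K) this follows from (2.1). In (S) we work mode by mode. Polynomial losses in $\ell$ and $\langle\sigma\rangle$ are harmless, because $F$ is smooth.

The function $\phi_\varsigma(x)=\phi(\sigma/\varsigma,\varsigma x)$ solves the same boundary value problem at frequency $\sigma$, with potential $\varsigma^2V(\varsigma x)$ and source $\varsigma^2f(\sigma/\varsigma,\varsigma x)$.

Now $V-\lambda/x^2$ is $O_\infty((1+\lambda)x^{-3}\log x)$ at infinity and is smooth at the centre, while $V$ decays exponentially at the horizon. Hence $d\cdot(\varsigma^2V(\varsigma x)-V(x))$ is a smooth $L^1$-valued function of $\varsigma$, with derivatives $O(1+\lambda)$. By Lemma 4.1 and a Neumann series, $\phi_\varsigma$ is smooth in $\varsigma$ near $1$.

Put $\mathcal S=x\partial_x-\sigma\partial_\sigma$. Differentiating in $\varsigma$ shows that $\mathcal S^j\phi$ obeys the boundary conditions, and that $\|\mathcal S^j\phi\|$ decreases rapidly in $\ell$ and $\sigma$. Since $\sigma\partial_\sigma=x\partial_x-\mathcal S$, it remains to estimate $x\partial_x$-derivatives. For bounded $x$ the equation does this.

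For large $x$ put $\alpha_j=e^{-i\sigma x}\mathcal S^j\phi=\mathcal S^j(r\widetilde\psi_{\ell m})$. Then $\alpha_j''+2i\sigma\alpha_j'=g_j$, where $g_j$ is a combination of $\alpha_0,\dots,\alpha_j$ with coefficients $O_\infty((1+\lambda)x^{-2})$. The boundary condition gives
$$\alpha_j'(x)=-\int_0^\infty e^{2i\sigma x'}g_j(x+x')\,dx'.$$
Differentiating under the integral bounds $x^i\partial_x^i\alpha_j$ inductively in terms of $\max_{j'\le j}\sup|\alpha_{j'}|$. This quantity is at most $|\sigma|^{-1}\max_{j'\le j}\|\mathcal S^{j'}\phi\|$.

The horizon end is the same, with $e^{i\sigma x}$ in place of $e^{-i\sigma x}$ and an additional exponentially decaying source. $\square$

### 4.3 The high angular modes

Let $\Pi(s)$ be the projection onto the $S_{\ell m}(s)$ with $\ell\ge L$.

**Proposition 4.3.** *Let $g$ belong to* (K), *or to* (S) *without a well. For every $N$ there is $L$ such that, for small imaginary $s$,*
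$$\Pi(s)\widetilde\psi=\sum_{j<N}s^j\psi_j+O(|s|^{N-1}\langle r\rangle^{-1}),\qquad\psi_j=O(\langle r\rangle^{-1}).$$

*Proof.* Let $P(s)=P_0+sP_1+s^2P_2$ be $-\varrho^2\Box_g$ with $\partial_\tau$ replaced by $s$. It commutes with $\Pi(s)$. The operator $P_1$ has first order and loses one power of $r$, and $P_2$ is a bounded function. The operators $P_0$ and $P_1$ preserve the spherical harmonic degree, while $P_2$ changes it by at most $2$.

Expand $\Pi(s)\varrho^2\widetilde F=\sum s^jG_j$. The Neumann series for the resolvent of the angular operator shows that the $j$-th Taylor coefficient of $\Pi(s)$ annihilates degrees below $L-j$. By self-adjointness, $G_j$ contains only degrees $\ge L-j$. We solve recursively
$$P_0\psi_j=G_j-P_1\psi_{j-1}-P_2\psi_{j-2},\qquad \psi_{-1}=\psi_{-2}=0,$$
so that $\psi_j$ also contains only degrees $\geq L-j$. We claim that $\psi_j=O(\langle r\rangle^{j-N-4})$ for $j<N$, if $L$ is large.

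In (S), each mode solves $-\partial_r(\Delta\partial_ry)+\lambda y=G$. If $|G|\le\langle r\rangle^{-i}$ and $\lambda$ is large in terms of $i$, then $\langle r\rangle^{-i}$ is a supersolution. So there is a regular solution with $|y|\le\langle r\rangle^{-i}$. The equation gives $|\partial_ry|\lesssim\lambda\langle r\rangle^{-i-1}$ away from the centre, and $P_1=0$ near the centre. The claim follows by induction. The remainder has source $O(|s|^N\langle r\rangle^{-3})$, which is also $O(r^2)$ at the centre, and Lemma 4.1 bounds it.

In (K), apply (2.1) to $F=\chi(\tau)\varrho^{-2}G$, where $G\in\mathcal A^3$ and $\hat\chi\ne0$ on $i[-1,1]$. This solves $P(s)y=G$ in $\mathcal A^1$, uniformly for $s\in i[-1,1]$. The solution is unique by §2.2, so $P_0^{-1}$ preserves degrees. For large $r$ its modes solve
$$-\partial_r(\Delta\partial_ry)+(\lambda-a^2m^2/\Delta)y=G.$$
The same supersolution gives $\psi_j\in\mathcal A^{N+4-j}$. The remainder has source $O(|s|^N)$ in $\mathcal A^3$, so it is $O(|s|^N)$ in $\mathcal A^1$. $\square$

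## 5. Asymptotics I: The leading-order term

Fix $\zeta\in C_c^\infty(-1,1)$ equal to $1$ near $0$, and let $0<\delta\le\frac12$. For a function $A(s)$ define
$$[A]_\tau=\frac1{2\pi}\int\zeta(\sigma\tau^{1-\delta})\,e^{-i\sigma\tau}A(-i\sigma)\,d\sigma.$$
We use three facts. The first two follow from integration by parts, each step of which gains $\tau^{-\delta}$.

- **(F1)** If $|(\sigma\partial_\sigma)^jA|\le C_j(|\sigma|+|\sigma|^{-1})^K$ for all $j$, with $K$ fixed, then the inverse Fourier transform of $A$ equals $[A]_\tau+O(\tau^{-\infty})$.
- **(F2)** If $A$ is holomorphic and $O(\tau^K)$ in $|s|\le2\tau^{\delta-1}$, then $[A]_\tau=O(\tau^{-\infty})$.
- **(F3)** We have $|[A]_\tau|\lesssim\tau^{\delta-1}\sup_{|\sigma|\le\tau^{\delta-1}}|A|$.

**Proposition 5.1.** *Fix $(\ell,m)$. If $k<\infty$ and $\delta$ is small enough, then for some $\epsilon>0$,*
$$[e^{sh}yS]_\tau=\Psi_{\ell m}+O(\tau^{-\epsilon}\mathcal E_{\ell m}).$$
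*If $k=\infty$, the left side is $O(\tau^{-\infty})$ and vanishes for $r\ge r_F$.*

*Proof.* The case $k=\infty$ follows from (2.5), (3.8) and (F2). Let $k<\infty$, and choose $\delta\ll\vartheta\ll\beta$ depending on $\ell$ and $k$.

**The region $r\le\tau^{1-\vartheta}$.** In (3.8), the term $y_1$ is negligible by (F2). The function $s^{-k}Je^{sh}pS$ is holomorphic and $O(\langle r\rangle^\ell)$ in a disc $|s|\le c/\langle r\rangle$. It therefore equals $I_{\ell m}W_{\ell m}+O(|s|\langle r\rangle^{\ell+1})$. By (3.3),
$$\mu Je^{sh}pS=\frac{c_\ell MI_{\ell m}W_{\ell m}}{(2\ell+1)!}s^{2\ell+k+2}\log s+O\Big(\langle r\rangle^\ell|s|^{2\ell+k+2}\big(|s|^\beta+\langle r\rangle|s\log s|\big)\Big).$$
The inverse transform of $s^{2\ell+k+2}\log s$ is $(2\ell+1)!\,T^{k+1}\tau^{-2\ell-2}$ for $\tau>0$. By (F1), the first term contributes $\Psi_{\ell m}+O(\tau^{-\vartheta}\mathcal E_{\ell m})$. By (F3), the second contributes $O(\tau^{-\vartheta/2}\mathcal E_{\ell m})$.

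**The region $r\ge\tau^{1-\vartheta}$.** Here $\omega\lesssim\tau^{\vartheta-1}$ and $h=\rho+2M\log\rho+\mathrm{const}+O(\rho^{-\beta})$. By (3.2),
$$e^{s\rho}\rho^\gamma\eta_C=\frac{s^{2\ell+1}}{(2\ell)!\,\rho^\ell}\int_0^\infty e^{-s\tau'}\big(\tau'(\tau'+2\rho)\big)^\ell\Big(\frac{\rho\tau'}{\tau'+2\rho}\Big)^\gamma d\tau'.$$
Rotate the contour to $s\tau'>0$. On this ray the logarithm of $\rho\tau'/(\tau'+2\rho)$ is $O(1+|\log|\tau'||)$, uniformly in $\rho$. Expanding the last factor in $\gamma$ gives
$$e^{s\rho}\rho^\gamma\eta_C=e_0+\gamma e_1+O(\omega^\ell|s\log s|^2).$$
Here $e_0=O(\omega^\ell)$ is a polynomial in $s$ with bounded coefficients. The function $e_1=O(\omega^\ell|\log s|)$ satisfies (F1) uniformly in $\rho$. Combining this with (2.5) and (3.4),
$$\sqrt\Delta\,e^{sh}yS=(\text{polynomial in }s)+\frac{2MI_{\ell m}Y_{\ell m}}{2\ell+1}s^{k+1}e_1+O(\omega^{\ell+k+1+\beta}).\tag{5.1}$$

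The polynomial is negligible by (F2). To invert $e_1$, use the identity
$$\partial_\tau^{2\ell+1}\Big[\big(\tau(\tau+2\rho)\big)^\ell\log\frac\tau{\tau+2\rho}\Big]=\frac{(-1)^\ell\ell!^2(2\rho)^{2\ell+1}}{\big(\tau(\tau+2\rho)\big)^{\ell+1}}.$$
To verify it, note that the left side is rational, has poles of order at most $\ell+1$ at $0$ and $-2\rho$, and is $O(\tau^{-2\ell-2})$ at infinity. The constant is read off at $\tau=0$.

The middle term of (5.1) therefore contributes
$$c_\ell MI_{\ell m}Y_{\ell m}\,\rho^{\ell+1}\,T^{k+1}\big[(\tau(\tau+2\rho))^{-\ell-1}\big]=\sqrt\Delta\,\big(\Psi_{\ell m}+O(r^{-1}\mathcal E_{\ell m})\big).$$
By (F3) the error contributes $O(\tau^{(\vartheta-1)(\ell+k+2+\beta)})$. In this region $r\mathcal E_{\ell m}\gtrsim\tau^{-\ell-k-2-\vartheta(\ell+1)}$, so the error is $O(\tau^{-\beta/2}r\mathcal E_{\ell m})$. $\square$

**Proof of Theorem 1.1(b).** Proposition 4.2 and (F1) give $\psi=[\widetilde\psi]_\tau+O(\tau^{-\infty}\langle r\rangle^{-1})$. By Proposition 4.3, (F2) and (F3), for every $N$ there is $L$ such that
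$$\psi=\sum_{\ell<L}\sum_{|m|\le\ell}[e^{sh}y_{\ell m}S_{\ell m}]_\tau+O(\tau^{-N}\langle r\rangle^{-1}).\tag{5.2}$$
The number $L$ does not depend on $\delta\le\frac12$. If $\psi$ has finitely many modes, Proposition 4.3 is not needed.

Take $N=n+1$ and apply Proposition 5.1 to each term. A mode attaining the minimum $n$ shows that $\mathcal E\gtrsim\tau^{1-n}(\tau+r)^{-1}$. The error in (5.2), and each mode with $\ell+k+2\ge n$, is $O(\tau^{-n}(\tau+r)^{-1})$. This proves (1.3). $\square$

The limits in Corollary 1.2 follow by letting $r/\tau\to0$ and $r/\tau\to\infty$ in $\Psi$. They are non-zero because the $Y_{\ell m}$ are linearly independent and the $w_{\ell m}$ have no zeros for $r>0$.

## 6. Solutions with vanishing charges

**Proof of Theorem 1.1(a).** All $J_{\ell m}$ vanish in a fixed disc. By (2.5) and completeness of the $S_{\ell m}(s)$, we have $\hat\psi(s)=0$ in $r\ge r_F$ for all small $s>0$. Since $\hat\psi$ is holomorphic in $\operatorname{Re}s>0$, it follows that $\psi=0$ for $r\ge r_F$. Recall that $F=0$ for $v>v_0$.

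In (S), each mode of $r\psi$ solves a $1+1$ dimensional wave equation, which we regard as an evolution in $x$. Let $t+x>v_0$. The triangle $\{|t'-t|\le x'-x\}$ lies in $\{v>v_0\}$, and the solution vanishes on its portion with large $x'$. Hence it vanishes at $(t,x)$. In Case II the set $\{v>v_0\}$ contains a Cauchy hypersurface, so the original solution is zero.

In (K), fix $v_1>v_0$ and $r_1>r_+$. Choose a smooth function $H\ge0$ on $(v_0,\infty)$ which vanishes at $v_1$, tends to $\infty$ at both ends, and satisfies
$$H'<\inf_{r\ge r_1}\frac{\Delta}{2(r^2+a^2)}.$$
For $c\ge r_1$, the conormal of the hypersurface $r=c+H(v)$ has squared length
$$\varrho^{-2}\big(\Delta-2(r^2+a^2)H'+a^2H'^2\sin^2\theta\big)>0.$$
So these hypersurfaces are non-characteristic, and their parts in $\{r\le r_F\}$ are compact. Decrease $c$ from $r_F$ to $r_1$. Holmgren's theorem gives $\psi=0$ at $v=v_1$, $r=r_1$. $\square$

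**Proof of Theorem 1.4(ii).** Solve the spherically symmetric characteristic problem backwards, with zero data on $\{v=v_0\}$ and non-zero, compactly supported data on the horizon between $\Sigma$ and $v=v_0$. Extend the solution by zero to $v\ge v_0$. $\square$

**Proof of Theorem 1.4(iii).** Let $n=\infty$, and let $\phi$ be a mode of $r\psi$, where $\psi$ is the solution before the cutoff. In Kruskal coordinates $\mathsf U=-e^{-\kappa u}\le0$, $\mathsf V=e^{\kappa v}\ge0$, it solves
$$\partial_{\mathsf U}\partial_{\mathsf V}\phi=\mathsf c(\mathsf U\mathsf V)\,\phi$$
with $\mathsf c$ real analytic.

By finite speed of propagation, $\phi$ vanishes on a square $\{-\mathsf U\le c,\ \mathsf V\le c\}$. By the argument for Theorem 1.1(a), it also vanishes for $\mathsf V\ge\mathsf V_0$. So $\phi_{\mathcal H}=\phi|_{\mathsf U=0}$ is supported in $[c,\mathsf V_0]$. If $\phi_{\mathcal H}=0$, then $\phi=0$ by uniqueness for the characteristic problem.

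Suppose that $\phi_{\mathcal H}\neq0$. Let $\phi^\sharp$ be the solution equal to $\phi_{\mathcal H}$ on $\mathsf U=0$ and to zero on $\mathsf V=0$. It vanishes for $\mathsf V\le c$, and it agrees with $\phi$ for $\mathsf U\ge-c$. For $\mathsf V>\mathsf V_0$, Riemann's formula expresses it as an integral over $[c,\mathsf V_0]$ against an analytic kernel. It is therefore analytic in that region, and so vanishes there for all $\mathsf U$.

Thus $\phi^\sharp$ is supported in a bounded interval of $v$. It is bounded, by Grönwall's inequality and the integrability of $V$. Its Laplace transform in $v$ is then bounded in $r$, locally uniformly in $s$. This transform is a non-zero constant multiple of $\hat\phi_{\mathcal H}(s)\,e^{-sx}rp(s,r)$.

Apply the maximum principle on a small circle about $s=0$ on which $\hat\phi_{\mathcal H}\ne0$. It shows that $rp(0,r)$ is bounded, which contradicts $p(0,r)\sim r^\ell$. $\square$

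## 7. Asymptotics II: The expansion to all orders

### 7.1 The monodromy at infinity

Under the hypothesis of Theorem 1.3, $E=\rho^{-2}\widetilde E(s,1/\rho)$, where $\widetilde E$ is holomorphic and vanishes to second order at the origin. In the variable $z=s\rho$, equation (3.1) becomes
$$\eta_{zz}=\Big(1+\frac{2\gamma}z+\frac{\lambda+\widetilde E(s,s/z)}{z^2}\Big)\eta.\tag{7.1}$$
Let $f(s,z)$ be the solution asymptotic to $e^{-z}z^{-\gamma}$ as $z\to+\infty$. It is holomorphic for $z$ on the Riemann surface of the logarithm and $|s|<c\min(1,|z|)$. Volterra iteration for $|z|\ge1$, and then inward from $|z|=1$, gives
$$|e^zz^\gamma f|\lesssim\min(1,|z|)^{-\ell}\qquad\text{for }|\arg z|\le\pi.\tag{7.2}$$
By (3.2), $\eta_+=c(s)s^\ell f(s,s\rho)$, where $c(s)$ is holomorphic and $c(0)\ne0$.

**Proposition 7.1.** *There are functions $\mu_0,H,\Xi$, holomorphic near the origin, such that*
$$\mu=\mu_0(s)+s^{2\ell+2}\log s\cdot H(s,s^2\log s),\qquad\sqrt\Delta\,Q=\Xi(s,s^2\log s)\,\eta_+.$$

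*Proof.* Let $\mathcal M(s)$ be the monodromy $\eta(\rho)\mapsto\eta(e^{2\pi i}\rho)$ of (3.1). It is holomorphic in $s$ and has determinant $1$. At $s=0$ the exponents at infinity are integers, so $\mathcal M(0)$ is unipotent. Hence $\mathcal N=(2\pi i)^{-1}\log\mathcal M$ is holomorphic and trace-free, and $\mathcal N(0)$ is nilpotent.

The formula for $\eta_+$ gives $\eta_+(e^{2\pi i}s)=\mathcal M\eta_+(s)$. So $\eta_0=e^{-\mathcal N\log s}\eta_+$ is single-valued in $s$. By (7.2) it is $O(|\log s|)$, and therefore it is holomorphic at $s=0$.

By (3.7), $\eta_+\to\tilde q(0)$ as $s\downarrow0$. This forces $\eta_0(0)=\tilde q(0)$ and $\mathcal N(0)\eta_0(0)=0$. We may thus write $\eta_0=\xi\sqrt\Delta\,q_0$ with $q_0=q+\mu_0p$, where $\xi$ and $\mu_0$ are holomorphic and $\xi(0)\neq0$.

Identifying $y$ with $\sqrt\Delta\,y$, write
$$\mathcal Nq_0=Bq_0+Ap,\qquad\mathcal Np=Cq_0-Bp,\qquad\nu^2=B^2+AC.$$
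Then $A(0)=B(0)=0$. Put $\Theta=\nu^{-1}\tanh(\nu\log s)$. Since $e^{\mathcal N\log s}=\cosh(\nu\log s)(1+\Theta\mathcal N)$,
$$\mu=\mu_0+\frac{A\Theta}{1+B\Theta},\qquad\eta_+=\xi\cosh(\nu\log s)(1+B\Theta)\sqrt\Delta\,Q.\tag{7.3}$$
Thus $\mu=\mu_0+A\log s\,(1+o(1))$. Comparison with (3.3) gives $A=O(s^{2\ell+2})$.

It remains to show that $B=O(s^2)$ and $\nu^2=O(s^4)$. Indeed, $\nu^2\log^2s$ and $B\log s$ are then holomorphic functions of $(s,s^2\log s)$, and (7.3) gives the result.

If $\ell=0$, the equation is even in $s$. Its static solutions $1$ and $\int dr/\Delta$ are single-valued near infinity. Hence $\mathcal N=O(s^2)$, as required.

If $\ell\ge1$, compute the monodromy of (7.1) on $|z|=1$. It differs by $O(s^2)$ from the Coulomb monodromy. The latter is unipotent, and equals the identity at $s=0$. Therefore
$$4\sin^2\pi\nu=\det(\mathcal M-1)=O(s^3).$$
Since $A=O(s^4)$, we obtain $B^2=\nu^2-AC=O(s^3)$. As $B$ is holomorphic, $B=O(s^2)$, and then $\nu^2=O(s^4)$. $\square$

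### 7.2 Proof of the expansions

By (5.2) it suffices to treat one mode with $k<\infty$. Take $\delta=\vartheta/2$.

For $r\le\tau^{1-\vartheta}$ use (3.8). The contributions of $y_1$ and $\mu_0$ are negligible by (F2). Expand $H$ and $Je^{sh}pS$ in Taylor series. After $j$ orders the remainder is $O(\tau^{\ell-\vartheta j/4})$, so it is controlled by (F3).

The terms are multiples of $s^{2\ell+k+2+j}\log^{i+1}s$ with $2i\le j$. For $\tau>0$, the inverse transform of such a term is $\tau^{-2\ell-k-3-j}$ times a polynomial of degree $i$ in $\log\tau$. With (F1), this proves (1.4).

For $r\ge\tau^\vartheta$, note that $r/\sqrt\Delta$ and $h-\rho-2M\log\rho$ are holomorphic in $1/\rho=s/z$. Also $e^{s\rho}\rho^\gamma=e^zz^\gamma s^{-\gamma}$. By (2.5), (7.2) and Proposition 7.1,
$$re^{sh}yS=s^{\ell+k}\,\Xi_1(s,s\log s)\,g(s,s\rho).$$
Here $\Xi_1$ is holomorphic. The function $g(s,z)$, which also depends on the angles, is holomorphic in $|s|<c\min(1,|z|)$ and obeys the bound in (7.2).

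Expand $\Xi_1$, and write $g=\sum s^jg_j(z)$. The remainder after $j$ orders is $O(\omega^{j/2})$, and $\omega\lesssim\tau^{-\min(\vartheta,1/2)}$. So (F3) controls it. The terms are multiples of
$$s^{\ell+k+j}\log^is\cdot g_{j'}(s\rho),\qquad i+j'\le j.$$
They satisfy (F1) uniformly in $\rho$, by Cauchy's estimates. By scaling, the inverse transform of each is $\tau^{-\ell-k-1-j}$ times a polynomial in $\log\tau$ of degree at most $i$, whose coefficients depend on $\rho/\tau$ and the angles.

If $i=j$, then $j'=0$. The function $z^\ell g_0(z)$ is a polynomial, because (7.1) at $s=0$ is the half-integer Bessel equation. In this case the degree in $\log\tau$ therefore drops to $j-1$, and the term $j=0$ contributes nothing. This proves (1.5).

### 7.3 Polyhomogeneity on Kerr

The blown-up space has three faces at infinity: $r/\tau=0$, the front face, and $\tau/r=0$. Their radial vector fields are $\tau\partial_\tau$, $\tau\partial_\tau+\rho\partial_\rho$ and $\rho\partial_\rho$ respectively. By (2.1), $r\psi$ is bounded and conormal.

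We use the standard criterion [Me, Chapter 4]. A conormal function is polyhomogeneous if, for each face and each $N$, some non-zero polynomial in the radial vector field maps it to a conormal function vanishing to order $N$ at that face, with orders at the other faces bounded below independently of $N$.

For the first face, take $\vartheta=1/N$ and a polynomial annihilating the sum in (1.4), with error of very high order. On each dyadic segment of an integral curve, the solution is close to an element of the finite-dimensional kernel of this polynomial. Interpolation with (2.1) shows that the image is $O(\tau^{-N})$, with all conormal derivatives, for $r\le\frac14\tau^{1-\vartheta}$. In the rest of $\{r\le\tau\}$ we have $(r/\tau)^N\gtrsim\tau^{-1}$, so (2.1) suffices.

For the front face argue in the same way with (1.5), using $r^{-N}\gtrsim\tau^{-1}$ when $r\lesssim\tau^{1/N}$.

For the last face put $\mathsf y=1/\rho$. For large $r$ the wave equation reads $T\partial_{\mathsf y}(r\psi)=\mathcal L(r\psi)$. Here $\mathcal L$ is a differential operator in $T$, $\mathsf y\partial_{\mathsf y}$ and rotations, with smooth stationary coefficients. Commute with $\partial_{\mathsf y}$ and integrate in $\tau$ from the past, where $\psi=0$. By induction, $\partial_{\mathsf y}^N(r\psi)=O(\tau^N)$, with all conormal derivatives. Since $\mathsf y^N\partial_{\mathsf y}^N$ is a polynomial in $\rho\partial_\rho$, the criterion holds. This completes the proof of Theorem 1.3. $\square$

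## 8. Stable trapping

We prove Theorem 1.4(i). Choose $x_1<x_2<x_3$ and $E_0$ with
$$V_0(x_2)<E_0<\min(V_0(x_1),V_0(x_3)),$$
and let $K=[x_1,x_3]\times\mathbb S^2$.

For large $\ell$, the lowest Dirichlet eigenvalue $\sigma_\ell^2$ of $-\partial_x^2+V$ on $[x_1,x_3]$ lies in $[c\lambda,E_0\lambda]$. Near the endpoints, $V-\sigma_\ell^2\ge c\lambda$. So the normalized eigenfunction and its derivative are $O(e^{-c\ell})$ in smaller neighbourhoods of the endpoints. Cutting off there gives $\phi_\ell\in C_c^\infty(x_1,x_3)$ with
$$\|\phi_\ell\|_{L^2}\to1,\qquad\|\phi_\ell\|_{C^j}\lesssim\ell^{j+1},\qquad\|(-\partial_x^2+V-\sigma_\ell^2)\phi_\ell\|_{L^2}\lesssim e^{-c\ell}.$$

The operator $-\partial_x^2+V$ is non-negative. By Duhamel's formula, the solution with data $(\phi_\ell,0)$ differs from $\cos(\sigma_\ell t)\phi_\ell$ by $O(t^2e^{-c\ell})$ in $L^2$. It thus has norm at least $\frac12$ on $[x_1,x_3]$ at some time comparable to $e^{c\ell/3}$.

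For each $\delta>0$, the maps from data to $t^\delta\psi(t)|_K\in L^2(K)$, $t\ge1$, therefore fail to be equicontinuous on the Fréchet space of smooth data supported in $K$. By the Banach–Steinhaus theorem they are unbounded on a residual set of data. Intersecting these sets over $\delta=1,\frac12,\frac13,\dots$ proves the claim. $\square$
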